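\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\HH}{\mathbb{H}^n}
\newcommand{\HB}{\overline{\mathbb{H}}{}^n}
\newcommand{\Isom}{\mathrm{Isom}}

\begin{document}

\title{Schottky limits of closed hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in every dimension, each convex cocompact free group of hyperbolic isometries is a geometric limit of torsion-free cocompact lattices, and lies in such a lattice after an arbitrarily small deformation. In dimension $3$ this goes back to Brooks. As a consequence, closed hyperbolic manifolds admit no Margulis constant that is independent of the dimension. The lattices are obtained by cutting and regluing arithmetic manifolds along hypersurfaces that need not be totally geodesic.
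\end{abstract}

\maketitle

A torsion-free discrete group $\Delta<\Isom(\HH)$ is a \emph{geometric limit} of torsion-free discrete groups $\Gamma_j$ if $\Gamma_j\to\Delta$ in the Chabauty topology. In that case, larger and larger compact pieces of $\Delta\backslash\HH$ embed in $\Gamma_j\backslash\HH$ with bilipschitz constants tending to $1$. One would like to know which groups are limits of cocompact lattices, and the first candidates are the \emph{Schottky groups}, by which we mean the nontrivial convex cocompact free groups.\footnote{We do not require the generators to pair round spheres, or even topological spheres. This matters for Theorem~\ref{margulis}; see Remark~\ref{round}.} For $n=2$, it suffices to replace the funnels of $\Delta\backslash\mathbb{H}^2$ by compact surfaces with geodesic boundary and pass to finite covers. For $n=3$, Brooks \cite{brooks} proved that every convex cocompact group has arbitrarily small deformations that are contained in cocompact lattices. His argument rests on circle packings and the associated reflection groups, and does not extend to higher dimensions. For general $n$, Bowen \cite{bowen} showed that a Schottky group can be perturbed into any given lattice, but only after passing to a finite-index subgroup, which forgets the short loops. Short loops were first produced in dimensions $n\geq4$ by the inbreeding construction of Agol \cite{agol}, Belolipetsky--Thomson \cite{BT}, and Bergeron--Haglund--Wise \cite{BHW}. Douba \cite{douba} combined inbreeding with the hybrids of Gromov and Piatetski-Shapiro \cite{GPS}, assembling a short closed geodesic out of segments lying in several arithmetic pieces. Douba and Huang \cite{DH} then showed that systoles of closed hyperbolic $n$-manifolds are dense in $(0,\infty)$; see \cite{BRR} for a recent use of these constructions. These results prescribe a single closed geodesic. As far as we know, the problem for Schottky groups has been open in every dimension $n\geq4$, already in rank $2$.

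The lattices we use come from quadratic forms. Let $k\subset\mathbb{R}$ be a totally real number field other than $\mathbb{Q}$, and let $f$ be a quadratic form over $k$ of signature $(n,1)$ whose nontrivial Galois conjugates are positive definite. We realize $\HH$ as a sheet of the hyperboloid $\{f=-1\}$, and write $\mathrm{O}'(f;A)$ for the group of isometries of $\HH$ with entries in a ring $A\subset\mathbb{R}$. A lattice contained in $\mathrm{O}'(f;k)$ is quasi-arithmetic in the sense of Vinberg \cite{vinberg}, but need not be arithmetic, since its elements may have denominators.

Our aim is to solve the above problem in all dimensions.

\begin{theorem}\label{main}
Let $n\geq2$ and let $\Delta<\Isom(\HH)$ be a Schottky group. Then there are arbitrarily small deformations of $\Delta$ that are contained in torsion-free cocompact lattices, and $\Delta$ is a geometric limit of torsion-free cocompact lattices.
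\end{theorem}

For $n\geq3$ some deformation is unavoidable, since lattices have algebraic traces. None is needed when the entries lie in $k$.

\begin{theorem}\label{retract}
Every Schottky group $\Delta<\mathrm{O}'(f;k)$ is a retract of a torsion-free cocompact lattice $\Gamma<\mathrm{O}'(f;k)$.
\end{theorem}

The plan of the proof is taken from \cite{douba}, and especially from the proof of Theorem~4 there. One cuts the desired configuration open along walls, extends the walls to closed hypersurfaces, embeds these in an arithmetic manifold by separating the group that their stabilizers generate, and then cuts and reglues. In \cite{douba} the configuration is a closed geodesic and the walls are hyperplanes. The new ingredient is Lemma~\ref{wall}, which provides closed walls of essentially arbitrary shape. (Hypersurfaces bent out of closed totally geodesic ones are used for a different purpose in \cite{HJ}.)

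Fix a point $o\in\HH$ and a torsion-free subgroup $\Lambda$ of finite index in $\mathrm{O}'(f;\mathcal{O}_k)$. Write $\HB=\HH\cup\partial\HH$. For a discrete group $\Theta$, let $L(\Theta)$ be its limit set and $\Omega(\Theta)=\partial\HH\setminus L(\Theta)$. Recall that $\Theta$ is convex cocompact if and only if the orbit $\Theta o$ is quasiconvex, and that $\Theta$ then acts properly and cocompactly on $\HH\cup\Omega(\Theta)$. We use the following facts.
\begin{enumerate}[label=(\roman*)]
\item\label{arith} The group $\Lambda$ is a cocompact lattice commensurated by $\mathrm{O}'(f;k)$. If $H\subset\HH$ is a hyperplane defined over $k$, then its stabilizer in $\Lambda$ acts cocompactly on $H$, so that the family $\Lambda H$ is locally finite.
\item\label{sep} Every convex cocompact subgroup $\Phi<\Lambda$ is an intersection of finite-index subgroups of $\Lambda$ \cite{BHW}. Consequently \cite{scott}, each compact subset of $\Phi\backslash\HH$ injects into $\Lambda'\backslash\HH$ for some finite-index subgroup $\Lambda'<\Lambda$ containing $\Phi$.
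\item\label{chain} For each $c\geq0$ there are $\ell_0,c'>0$ with the following property. Suppose that $x_0,\dots,x_j\in\HH$ satisfy $d(x_{i-1},x_i)\geq\ell_0$, and that the Gromov products $(x_{i-1}\,|\,x_{i+1})_{x_i}$ are at most $c$. Then the broken geodesic through the $x_i$ is at Hausdorff distance at most $c'$ from $[x_0,x_j]$. This is a form of the local-to-global principle for quasigeodesics \cite[Ch.~3]{CDP}.
\end{enumerate}

The first lemma is a version of combination theorems of Gitik \cite{gitik} and Baker--Cooper \cite{BC}. We include the argument because we need to locate the limit set.

\begin{lemma}\label{combine}
Let $Q_1,\dots,Q_m<\Lambda$ be convex cocompact, and let $O\subset\partial\HH$ be an open set containing their limit sets. Then there is a convex cocompact group $R<\Lambda$ with $L(R)\subset O$ that contains a finite-index subgroup of each $Q_i$.
\end{lemma}

\begin{proof}
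By induction we may assume $m=2$. The group $E=Q_1\cap Q_2$ is convex cocompact, and a point at bounded distance from both $Q_1o$ and $Q_2o$ is at bounded distance from $Eo$. Call $p\in\Lambda$ \emph{minimal} if it moves $o$ least among the elements of $pE$.

Let $p$ be a minimal element of one of the $Q_i$, let $q$ be an element of the other, and put $t=(p^{-1}o\,|\,qo)_o$. The point of $[o,p^{-1}o]$ at distance $t$ from $o$ is uniformly close to $[o,qo]$, and hence to both $Q_1o$ and $Q_2o$. It therefore lies within $c$ of $eo$ for some $e\in E$, where $c$ depends only on $Q_1$ and $Q_2$. Thus
\[
d(o,po)\leq d(o,peo)=d(p^{-1}o,eo)\leq d(o,po)-t+c,
\]
so that $t\leq c$. Let $\ell_0$ and $c'$ be given by \ref{chain}, and let $\ell\geq\ell_0$. By \ref{sep}, there are finite-index subgroups $Q_i'<Q_i$ containing $E$ such that each element of $Q_i'\setminus E$ moves $o$ by at least $\ell$. Put $R=\langle Q_1',Q_2'\rangle$.

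Any $\gamma\in R\setminus E$ is a product $q_1\cdots q_j$ of elements lying alternately in $Q_1'\setminus E$ and $Q_2'\setminus E$. By pushing elements of $E$ to the right, we may assume that $q_1,\dots,q_{j-1}$ are minimal. Then \ref{chain} applies to the points $x_i=q_1\cdots q_io$. Each segment $[x_{i-1},x_i]$ stays uniformly close to $Ro$, and hence so does $[o,\gamma o]$. The same is true for $\gamma\in E$, so $R$ is convex cocompact. Moreover, for $\gamma\notin E$ the segment $[o,\gamma o]$ passes within $c'$ of $q_1o$, which is a point of $Q_1o\cup Q_2o$ at distance at least $\ell$ from $o$. It follows that $L(R)\subset O$ once $\ell$ is large enough.
\end{proof}

\begin{lemma}\label{wall}
Let $A_0,A_1\subset\HB$ be disjoint compact sets, each of which meets $\partial\HH$. Then there are a convex cocompact group $\Theta<\Lambda$ with $L(\Theta)\cap(A_0\cup A_1)=\emptyset$ and a smooth $\Theta$-invariant function $w\colon\HH\to[0,1]$ such that $w=i$ on $A_i\cap\HH$, the value $\frac12$ is regular, and $\Theta$ acts cocompactly on $w^{-1}(\frac12)$.
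\end{lemma}

\begin{proof}
Give $\partial\HH$ the angular metric seen from $o$. Put $A_i^\infty=A_i\cap\partial\HH$, let $3\eta$ be the distance between $A_0^\infty$ and $A_1^\infty$, and let $O$ be the open $\eta$-neighborhood of $A_1^\infty$. Cover $A_1^\infty$ by finitely many open round disks of diameter $<\eta$, each meeting $A_1^\infty$, whose boundary spheres bound hyperplanes $H_1,\dots,H_m$ defined over $k$. Applying Lemma~\ref{combine} to the stabilizers of the $H_j$, we obtain a convex cocompact group $R<\Lambda$ with $\partial H_j\subset L(R)\subset O$ for all $j$.

Call a hyperplane \emph{small} if its boundary sphere bounds a disk of diameter $<\eta$. The hyperplanes that are not small all meet a fixed ball about $o$, so by \ref{arith} only finitely many of them belong to $RH_j$. Since $H_j$ is small and its stabilizer is separable by \ref{sep}, we may replace $R$ with a finite-index subgroup so that every member of the locally finite family $\mathcal{H}=\bigcup_jRH_j$ is small. The corresponding small disks have their boundary spheres in $L(R)\subset O$, and so they miss $A_0^\infty$.

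Let $P$ be the closure of the component of $\HH\setminus\bigcup\mathcal{H}$ containing $o$. This is a convex set, and its ideal boundary $\partial_\infty P$ is the complement of the union of the open small disks. Hence
\[
A_0^\infty\subset\Omega^0:=\partial_\infty P\setminus L(R),\qquad A_1^\infty\subset\Omega^1:=\partial\HH\setminus\partial_\infty P.
\]
Let $C$ be the closed convex hull of $Ro$. It has ideal boundary $L(R)$ and contains every member of $\mathcal{H}$. The set $\Omega^1$ is clearly open. So is $\Omega^0$, because a point outside $L(R)$ has a connected neighborhood in $\HB$ that misses $C$, and therefore misses all members of $\mathcal{H}$.

Now let $\Theta$ be the stabilizer of $P$ in $R$. The $R$-translates of $P$ form a locally finite family and $R$ acts cocompactly on $C$, so $\Theta$ acts cocompactly on the convex set $P\cap C$. Thus $\Theta$ is convex cocompact with limit set $\partial_\infty P\cap L(R)$, and $\Omega(\Theta)$ is the disjoint union of the open $\Theta$-invariant sets $\Omega^0$ and $\Omega^1$.

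In particular, $A_0\cup A_1$ is a compact subset of $\HH\cup\Omega(\Theta)$. Since $\Theta$ is residually finite, we may pass to a finite-index subgroup so that no $\Theta$-translate of $A_0$ meets $A_1$. Then $A_0\cup\Omega^0$ and $A_1\cup\Omega^1$ have disjoint compact images in the compact manifold $\Theta\backslash(\HH\cup\Omega(\Theta))$, and these images cover its boundary. Choose a smooth function from this manifold to $[0,1]$ that equals $0$ on the first image and $1$ on the second. By Sard's theorem, we can compose it with a diffeomorphism of $[0,1]$ so that $\frac12$ is a regular value. Its lift to $\HH$ is the required $w$.
\end{proof}

\begin{proof}[Proof~of~Theorem~\ref{retract}]
Choose a basis of $\Delta$, let $S$ be the set of basis elements and their inverses, and let $T$ be the corresponding Cayley tree. Since $\Delta$ acts freely and properly on $\HH\cup\Omega(\Delta)$, there is a continuous equivariant map $h\colon\HH\cup\Omega(\Delta)\to T$. It extends continuously to a map $\HB\to T\cup\partial T$. Indeed, the action is cocompact, the orbit map identifies $\partial T$ with $L(\Delta)$, and if $\delta_j\in\Delta$ tends to a point of $\partial T$, then the $\delta_j$-translates of any compact subset of $\HH\cup\Omega(\Delta)$ shrink to the corresponding limit point.

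For $s\in S$, identify the edge of $T$ running from the identity to $s$ with $[0,1]$. Let $u_s\colon\HB\to[0,1]$ be $h$ followed by the nearest-point retraction onto this edge. The sets $\{u_s>0\}$ are pairwise disjoint, and $u_{s^{-1}}=1-u_s\circ s$. In particular, the open sets $V_s=\{0<u_s<1\}$ are pairwise disjoint.

\smallskip
\emph{Choosing the walls.} For each basis element $s$, apply Lemma~\ref{wall} to the sets $A_i=u_s^{-1}(i)$, each of which contains a fixed point of $s$. This gives a group $\Theta_s$ and a function $w_s$. By \ref{arith}, we may pass to a finite-index subgroup so that $\Theta_s<\Lambda\cap s\Lambda s^{-1}$. Define
\begin{equation}\label{match}
\Theta_{s^{-1}}=s^{-1}\Theta_ss,\qquad w_{s^{-1}}=1-w_s\circ s,
\end{equation}
and put $W_s=w_s^{-1}(\frac12)$ for all $s\in S$. Then, for all $s\in S$, we have $\Theta_s<\Lambda$, the functions $w_s$ and $u_s$ agree on $\HH\setminus V_s$, both $W_s$ and $L(\Theta_s)$ lie in $V_s$, and $sW_{s^{-1}}=W_s$.

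There is a unique equivariant map $h'\colon\HH\to T$ with the following property: whenever $h(x)$ lies on the edge from the identity to $s$, the point $h'(x)$ is the point of that edge with parameter $w_s(x)$. It is well defined and continuous by \eqref{match} and because $w_s=u_s$ outside $V_s$. Under $h'$, the midpoint of that edge pulls back to $W_s$, and the closed ball of radius $\frac12$ about the identity pulls back to
\[
D=\{x\in\HH : w_s(x)\leq\tfrac12\text{ for all }s\in S\}.
\]
Thus $N=\Delta\backslash\HH$ is obtained from $D$ by gluing $W_{s^{-1}}$ to $W_s$ via $s$, and the map $D\to N$ is proper. Let $K\subset N$ be a union of loops that represent the basis of $\Delta$ and are based at the image of an interior point of $D$. Choose a closed ball $B\subset\HH$ whose interior contains the preimage of $K$ in $D$.

\smallskip
\emph{Embedding the walls.} The limit sets $L(\Theta_s)$ are pairwise disjoint. Hence the Gromov products $(\theta o\,|\,\theta'o)_o$, for $\theta\in\Theta_s$ and $\theta'\in\Theta_t$ with $s\neq t$, are bounded by some $c$. Let $\ell_0$ be given by \ref{chain}. The set $Y_s=(\HB\setminus V_s)\cup B$ is a compact subset of $\HH\cup\Omega(\Theta_s)$. By residual finiteness, we may replace the $\Theta_s$ with finite-index subgroups, still satisfying \eqref{match}, so that
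\begin{equation}\label{deep}
d(o,\theta o)\geq\ell_0\quad\text{and}\quad\theta Y_s\subset V_s\setminus B\qquad\text{for all }\theta\in\Theta_s\setminus\{1\}.
\end{equation}
Let $\Phi<\Lambda$ be the group generated by the $\Theta_s$. Each nontrivial $\varphi\in\Phi$ is a product $\theta_1\cdots\theta_j$ with $\theta_i\in\Theta_{s_i}\setminus\{1\}$ and $s_i\neq s_{i+1}$. Applying \ref{chain} to the points $\theta_1\cdots\theta_io$, we see as in Lemma~\ref{combine} that $\Phi$ is convex cocompact.

Since $V_t\subset Y_s$ for $t\neq s$, condition \eqref{deep} gives $\varphi B\subset V_{s_1}\setminus B$. Next let $t\in S$, and suppose $\varphi\notin\Theta_t$. To locate $\varphi W_t$, we may discard the last letter of $\varphi$ if necessary and assume $s_j\neq t$. By \eqref{deep}, the set $\theta_2\cdots\theta_jW_t$ lies in some $V_s$ with $s\neq s_1$, so it is contained in $Y_{s_1}$ and misses $W_{s_1}$. Therefore $\varphi W_t$ lies in $V_{s_1}\setminus B$ and misses $\theta_1W_{s_1}=W_{s_1}$. It thus meets neither $B$ nor any of the $W_s$.

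We conclude that the ball $B$ and the closed hypersurfaces $\Sigma_s=\Theta_s\backslash W_s$ embed in $\Phi\backslash\HH$, that the $\Sigma_s$ are pairwise disjoint there, and that $\Sigma_s\cap B=W_s\cap B$. Their union is compact. So by \ref{sep}, the same statements hold in a closed manifold $M=\Lambda'\backslash\HH$ with $\Phi<\Lambda'<\Lambda$.

\smallskip
\emph{Regluing.} The hypersurface $\Sigma_s$ may be disconnected, but this is harmless. A neighborhood of $\Sigma_s$ in $M$ is identified with a neighborhood of $\Sigma_s$ in $\Theta_s\backslash\HH$, and so has a lower side $\{w_s\leq\frac12\}$ and an upper side $\{w_s\geq\frac12\}$. By \eqref{match}, the element $s$ induces an isometry from a neighborhood of $\Sigma_{s^{-1}}$ to a neighborhood of $\Sigma_s$ that takes the lower side to the upper side and vice versa.

Cut $M$ along all the $\Sigma_s$, and let $\Sigma_s^-$ and $\Sigma_s^+$ be the copies of $\Sigma_s$ bounding the lower and upper sides. For each basis element $s$, use $s$ to glue $\Sigma_{s^{-1}}^-$ to $\Sigma_s^-$ and $\Sigma_{s^{-1}}^+$ to $\Sigma_s^+$. Each seam then has a neighborhood isometric to a neighborhood of $\Sigma_s$ in $\Theta_s\backslash\HH$. The result is therefore a closed hyperbolic manifold $M'$, and it has an atlas whose transition maps lie in $\mathrm{O}'(f;k)$.

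The set $D\cap B$ sits in the cut manifold with its faces $W_s\cap B$ on the $\Sigma_s^-$, and these faces are glued just as they are in $N$. Hence a neighborhood of $K$ in $N$ embeds in $M'$, compatibly with the two atlases. The component of $M'$ containing $K$ is closed, hence complete. Its holonomy group is thus a torsion-free cocompact lattice $\Gamma<\mathrm{O}'(f;k)$, and $\Gamma$ contains the holonomy group $\Delta$ of $K$.

Finally, the lower seams are disjoint two-sided closed hypersurfaces in $M'$, one for each basis element. Mapping a collar of each onto the corresponding petal of the rose $\Delta\backslash T$, and everything else to the vertex, yields a homomorphism $r\colon\Gamma\to\Delta$. A loop in $K$ crosses the lower seams exactly as its image under $h'$ crosses the midpoints of the petals. So $r$ is the identity on $\Delta$.
\end{proof}

\begin{proof}[Proof~of~Theorem~\ref{main}]
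Fix any $k$ and $f$ as above, and suppose first that $\Delta<\mathrm{O}'(f;k)$. Let $r\colon\Gamma\to\Delta$ be given by Theorem~\ref{retract}. We use the standard argument that retracts are separable; compare \cite{LR}. The entries of $\Gamma$ lie in $A=\mathcal{O}_k[1/m]$ for some positive integer $m$. Choose a prime $p$ not dividing $m$, and put
\begin{equation}\label{tower}
\Gamma_j=\{\gamma\in\Gamma:\gamma\equiv r(\gamma)\bmod p^jA\}.
\end{equation}
Two homomorphisms to a finite group agree on a subgroup of finite index, so the $\Gamma_j$ are torsion-free cocompact lattices. They are nested and their intersection is $\Delta$, so they converge to $\Delta$.

In general, $\mathrm{O}'(f;k)$ is dense in $\Isom(\HH)$, because the reflections in hyperplanes defined over $k$ are dense among all reflections. By perturbing a basis of $\Delta$, we obtain homomorphisms $\rho_i\colon\Delta\to\mathrm{O}'(f;k)$ converging to the inclusion. By the local-to-global principle, the orbit maps of the $\rho_i$ are uniform quasi-isometric embeddings for large $i$. Hence the $\rho_i$ are eventually injective, and their images are Schottky groups converging geometrically to $\Delta$. The first case applies to each of these images, and a diagonal argument completes the proof.
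\end{proof}

\begin{remark}
The lattices \eqref{tower} have no unexpected short lengths. More precisely, given $t>0$, for large $j$ every nontrivial element of $\Gamma_j$ of translation length $\leq t$ is conjugate in $\Isom(\HH)$ to an element of $\Delta$. Indeed, such elements fall into finitely many conjugacy classes of $\Gamma$, say those of $\gamma_1,\dots,\gamma_l$. If the class of $\gamma_i$ meets $\Gamma_j$, then the characteristic polynomials of $\gamma_i$ and $r(\gamma_i)$ are congruent modulo $p^jA$. For large $j$ this forces them to be equal, and a loxodromic isometry is determined up to conjugacy by its characteristic polynomial.

Taking $\Delta$ cyclic, we find that every loxodromic element of $\mathrm{O}'(f;k)$ is the holonomy of a shortest closed geodesic in some closed hyperbolic $n$-manifold. So the density theorem of \cite{DH} persists when one prescribes the rotational part of the geodesic along with its length.
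\end{remark}

By the Margulis lemma, there is for each $n$ a largest $\mu_n>0$ such that, in any discrete subgroup of $\Isom(\HH)$, the elements moving a given point by less than $\mu_n$ generate a virtually nilpotent group. Examples of Kapovich, described in \cite[\S5]{belolipetsky}, show that $\mu_n\to0$. They are free groups of infinite covolume, and leave open the possibility that closed manifolds obey a Margulis lemma with a constant independent of the dimension. Theorem~\ref{main} rules this out.

\begin{theorem}\label{margulis}
For each $\epsilon>0$ there is an $n_0$ with the following property. For every $n\geq n_0$, some closed hyperbolic $n$-manifold contains two loops of length $<\epsilon$, based at the same point, that generate a free subgroup of rank $2$ in its fundamental group.
\end{theorem}

\begin{proof}
By Theorem~\ref{main}, it suffices to find a Schottky group of rank $2$ whose basis elements move a point by $\epsilon/2$. Kapovich's idea is to make long strings of consecutive edges of the Cayley tree mutually orthogonal. Here is one way to do so.

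Let $F$ be the free group on $a$ and $b$, and let $m$ be a large integer. Choose a finite quotient $Q$ of $F$ in which no nontrivial element of length $\leq m$ dies. Let $\mathcal{E}=Q\times\{a,b\}$ be the edge set of the Cayley graph of $Q$, and put $n_0=|\mathcal{E}|$. For $n\geq n_0$, choose orthonormal tangent vectors at $o\in\HH$ indexed by $\mathcal{E}$. For $g\in F$, let $U_g$ be the isometry fixing $o$ that permutes these vectors by left multiplication and is trivial on their orthogonal complement. For $e\in\mathcal{E}$, let $\tau_e$ be the pure translation of length $\epsilon/2$ along the geodesic through $o$ in the direction $e$. Then $U_g\tau_eU_g^{-1}=\tau_{ge}$. Define a representation $\rho$ of $F$ by
\[
\rho(a)=\tau_{(1,a)}U_a,\qquad\rho(b)=\tau_{(1,b)}U_b.
\]
Both generators move $o$ by $\epsilon/2$.

If $g$ is a reduced word of length $l\leq m$, then $\rho(g)=\tau_{e_1}^{\pm1}\cdots\tau_{e_l}^{\pm1}U_g$, where $e_1,\dots,e_l$ are the edges traversed by $g$ in the Cayley graph of $Q$. These edges are distinct. In the hyperboloid model, it follows that $\cosh d(o,\rho(g)o)=\cosh^l(\epsilon/2)$, and so
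\[
l\log\cosh(\epsilon/2)\leq d(o,\rho(g)o)\leq l\epsilon/2.
\]
Thus the orbit map sends geodesics of $F$ to $m$-local quasigeodesics whose constants depend only on $\epsilon$. The constants in the local-to-global principle \cite[Ch.~3]{CDP} do not depend on $n$. So if $m$ is large enough in terms of $\epsilon$ alone, the orbit map is a quasi-isometric embedding, and $\rho(F)$ is a Schottky group of rank $2$.
\end{proof}

\begin{remark}\label{round}
If a basis of $\Delta$ pairs the boundaries of disjoint half-spaces, then the walls in the proof of Theorem~\ref{retract} can be taken to be hyperplanes, and the construction stays close to those of \cite{douba,DH}. Such groups cannot yield Theorem~\ref{margulis}. Indeed, if both generators of such a group of rank $2$ move a point $x$ by less than $\epsilon$, then at least three of the four half-spaces come within $\epsilon$ of $x$. For small $\epsilon$, their ideal boundaries, seen from $x$, would be three disjoint round disks of radius $>\pi/3$, which is impossible in any dimension.

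Freeness of $\Delta$ was used to find walls that avoid its limit set. We make no claim about the extension of Brooks's theorem to arbitrary convex cocompact groups in dimensions $n\geq4$.
\end{remark}

\end{document}
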